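\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm*}{Theorem}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dn}{{\downarrow}}

\begin{document}
\title{Minimal non-standard Kakutani classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct ergodic transformations of zero entropy which are not loosely Bernoulli, although every proper factor of every Kakutani equivalent transformation is. Hence Katok's order on Kakutani classes has minimal elements above the standard class. More generally, the lattice of down-sets of any countable partially ordered set is an initial segment of this order. The order itself is not a lattice.
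\end{abstract}

\maketitle

\section{Introduction}
Given a countable partially ordered set, we construct an ergodic transformation for which the Kakutani classes lying below it correspond exactly to the down-sets of the given set.

A \emph{transformation} will mean an ergodic, invertible, measure preserving map of a standard probability space. Two aperiodic transformations $T$ and $S$ are (Kakutani) \emph{equivalent} if they have isomorphic induced maps $T_A$ and $S_B$ \cite{Kak}. We say that $T$ \emph{majorizes} $S$, and write $S\preceq T$, if some $S_B$ is a factor of some $T_A$. This relation, introduced by Katok \cite{Kat}, is transitive and depends only on the equivalence classes. The classes majorized by $T$ form the \emph{initial segment} of $T$. A transformation is \emph{standard}, or loosely Bernoulli of zero entropy, if it is equivalent to an irrational rotation. Odometers are standard. When speaking of factors, we count finite cycles as standard too.

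Katok \cite{Kat} proved that the standard class lies below all the others. The first non-standard transformations of zero entropy are due to Feldman \cite{Fel} and Katok, and Ornstein, Rudolph and Weiss \cite{ORW} found uncountably many classes. The next question about the order is whether anything lies immediately above its least element: is there a non-standard class which majorizes only itself and the standard class? To our knowledge this has not been settled, and the initial segment has not been determined for any non-standard transformation of zero entropy.

Most later work concerns telling classes apart. Ratner's invariant \cite{Rat} separates the Cartesian powers of the horocycle flow and was computed for unipotent flows in \cite{KVW}. Gerber and Kunde \cite{GK} showed that the equivalence relation is not Borel. Closest to the present paper are two rigidity results, the example of Fieldsteel and Rudolph \cite{FR} with trivial Kakutani centralizer and the time change rigidity of unipotent flows of Lindenstrauss and Wei \cite{LW}. These describe the equivalences between given systems. To find an initial segment one has to control an arbitrary factor of an arbitrary induced map. We prove the following.

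\begin{thm*}[See Theorems \ref{thm:poset}, \ref{thm:atoms} and \ref{thm:group}]
\leavevmode
\begin{itemize}
\item[(i)] There is a continuum of pairwise inequivalent non-standard transformations $T$ of zero entropy such that every proper factor of every transformation equivalent to $T$ is standard.
\item[(ii)] For every countable partially ordered set $J$ there is a transformation of zero entropy whose initial segment is isomorphic to the lattice of down-sets of $J$.
\item[(iii)] For every finite group $G$ there is a transformation of zero entropy whose initial segment, with the standard class removed, is isomorphic to the set of conjugacy classes of subgroups of $G$ under reverse inclusion.
\end{itemize}
\end{thm*}

Part (i) answers the question. By (ii), every finite distributive lattice is an initial segment, and so are every countable successor ordinal and the power set of $\mathbb{N}$. The choice $J=\mathbb{Z}$ gives a non-standard class with no minimal non-standard class below it. From (iii) we deduce that two classes need not have a greatest lower bound or a least upper bound. Parts (i) and (ii) are counterparts of theorems of Spector \cite{Spe} and Lachlan \cite{Lac} on Turing degrees.

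Our transformations are extensions of an odometer, built from one array of random maps at each scale. Random words carrying a system of equivalence relations were used by Foreman, Rudolph and Weiss \cite{FRW}, and reading factors off self-joinings goes back to Rudolph \cite{Rud} and Veech \cite{Vee}. The new step is Theorem \ref{thm:rigid}: any non-standard factor of any induced map remembers the orbit of the odometer, and this allows us to undo the inducing.

\subsection*{Notation}
We write $[M]=\{1,\dots,M\}$ and take logarithms to base $2$. Functions are real valued. The normalized restriction of $\mu$ to $A$ is $\mu_A$, and $T|\cA$ is the factor given by an invariant $\sigma$-algebra $\cA$. For a finite set $\Theta$, the \emph{density} of $E\subset\Theta^2$ is $\beta(E)=|E|/|\Theta|^2$.

For finite words $u,v$, let $d(u,v)$ be the least number of insertions and deletions which turn $u$ into $v$. It equals $|u|+|v|-2\ell$, where $\ell$ is the length of a longest common subsequence. On words of length $m$, the ratio $d/2m$ is the usual $\bar f$ distance. Given a transformation $(Y,\nu,S)$ and a finite partition $P$, let $y[m]$ be the $P$-name of $y,Sy,\dots,S^{m-1}y$. By Lemma \ref{lem:kingman} there is a constant $\kappa(P)$ such that
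\begin{equation}\label{eq:kappa}
\frac1m\, d\big(y[m],y'[m]\big)\xrightarrow[m\to\infty]{}\kappa(P)\qquad \nu\times\nu\text{-almost everywhere.}
\end{equation}
We use one theorem from the theory of Kakutani equivalence, the standardness criterion \cite{Kat}, \cite{ORW}: \emph{$S$ is standard if and only if $\kappa(P)=0$ for every finite partition $P$.}

\section{Random lists of maps and monotone matchings}
Let $\Theta,\Theta'$ be finite sets and let $\sim$ be a reflexive and symmetric relation on $\Theta'$. A finite family $\cH$ of maps $\Theta'\to\Theta$ is \emph{admissible} if a uniformly chosen $\varphi\in\cH$ has the following properties.
\begin{itemize}
\item[(a)] For every $\theta\in\Theta'$, the letter $\varphi(\theta)$ is uniform on $\Theta$.
\item[(b)] If $\theta\not\sim\theta'$, then $\varphi(\theta)$ and $\varphi(\theta')$ are independent.
\end{itemize}
A list $\varphi_0,\dots,\varphi_{N-1}$ of members of $\cH$ is \emph{balanced} if all members occur in it equally often. It is \emph{transversal} if the following holds. Suppose that $\theta,\theta'\in\Theta'$, $E\subset\Theta^2$ and indices $p_1<\dots<p_r$, $p_1'<\dots<p_r'$ satisfy
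\begin{equation}\label{eq:match}
\big(\varphi_{p_i}(\theta),\varphi_{p_i'}(\theta')\big)\in E,\qquad 1\le i\le r.
\end{equation}
Suppose also that $\theta\not\sim\theta'$, or that $p_i\ne p_i'$ for all $i$. Then $\beta(E)^r\ge 2^{-9N}$.

It is essential that $E$ is arbitrary here. Later it will come from a factor about which nothing is known when the list is chosen.

\begin{proposition}\label{prop:list}
If $\cH$ is admissible, there is a balanced transversal list of length $N$ for every sufficiently large multiple $N$ of $|\cH|$.
\end{proposition}
\begin{proof}
Choose the $\varphi_p$ independently and uniformly. Fix $\theta,\theta',E$ and indices which satisfy the second assumption and for which $\beta(E)^r<2^{-9N}$. Each set $\{p_i,p_i'\}$ meets at most two of the others, so at least $r/3$ of these sets can be chosen pairwise disjoint. The corresponding pairs in \eqref{eq:match} are independent. Each is uniform on $\Theta^2$, by (a) if $p_i\ne p_i'$ and by (a) and (b) otherwise. Hence \eqref{eq:match} has probability at most $\beta(E)^{r/3}<2^{-3N}$.

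There are at most $|\Theta'|^2\,2^{|\Theta|^2}4^N$ choices of the data, so the list fails to be transversal with probability $O(2^{-N})$. It is balanced with probability at least $(N+1)^{-|\cH|}$, because the constant vector is the most likely vector of multiplicities. For large $N$ the second probability exceeds the first.
\end{proof}

\section{Definition of the transformation and proof of rigidity}\label{sec:def}
For every $k\ge0$ we fix the following data:
\begin{itemize}
\item a finite alphabet $\Theta_k$ with a reflexive and symmetric relation $\sim$ of density at most $2^{-2^k}$;
\item an admissible family $\cH_k$ of maps $\Theta_{k+1}\to\Theta_k$;
\item a balanced transversal list $(\varphi_{k,p})_{0\le p<N_k}$ from $\cH_k$, with $N_k\ge|\Theta_{k+1}|$.
\end{itemize}
The first two items will be specified in Section \ref{sec:ex}, and the third is supplied by Proposition \ref{prop:list}. Let
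\[
X=\big\{(p_k,\theta_k)_{k\ge0}:\ 0\le p_k<N_k,\ \theta_k\in\Theta_k,\ \theta_k=\varphi_{k,p_k}(\theta_{k+1})\big\}.
\]
We call $p_k$ the \emph{digit} and $\theta_k$ the \emph{letter} at level $k$. Put $h_0=1$, $h_{k+1}=N_kh_k$ and $s_k=\sum_{l<k}p_lh_l$. The pair $(s_{k+1},\theta_{k+1})$ determines $(s_k,\theta_k)$, and $X$ is the inverse limit of the finite sets $\{0,\dots,h_k-1\}\times\Theta_k$. By (a) and balance, the uniform measures on these sets are consistent. They define a probability measure $\mu$ on the Borel $\sigma$-algebra $\cB$ of $X$.

For almost every $x$ define $Tx$ by
\[
s_k(Tx)=s_k(x)+1,\qquad \theta_k(Tx)=\theta_k(x)\qquad\text{whenever }s_k(x)<h_k-1 .
\]
Then $T$ is invertible and preserves $\mu$. Each orbit is cut into \emph{$k$-blocks} of length $h_k$, along which $s_k$ runs from $0$ to $h_k-1$ and $\theta_k$ is constant.

Every $(k+1)$-block contains all values of $(s_k,\theta_k)$ equally often. So the ergodic averages of any function of $(s_k,\theta_k)$ converge to its mean, and $T$ is ergodic. For $l\le k$, a name of length $n$ for the partition by $(s_l,\theta_l)$ is determined by one value of $s_k$ and at most $n/h_k+2$ letters of $\Theta_k$. Since $|\Theta_k|\le h_k$ for $k\geq 1$ and $h_k\to\infty$, the entropy of $T$ is zero.

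The map $o(x)=(p_k)_{k\ge0}$ is a factor map onto an odometer $R$, whose $\sigma$-algebra we denote by $\cO$. The map $R$ has no periodic points, and two digit sequences which agree from some level on lie on one $R$-orbit.

\begin{theorem}\label{thm:rigid}
\leavevmode
\begin{itemize}
\item[(i)] Let $\pi$ be a factor map from $T_A$ onto a non-standard transformation $S$. Then $S$ is equivalent to $T|\cA$ for some invariant $\cA\supset\cO$. Moreover, if $\pi$ is not an isomorphism, then one can take $\cA\ne\cB$.
\item[(ii)] Let $\cA,\cA'\supset\cO$ be invariant. If $T|\cA'$ is non-standard and $T|\cA'\preceq T|\cA$, then there is a factor map $\Phi$ from $T|\cA$ onto $T|\cA'$ with $o\circ\Phi=o$.
\end{itemize}
\end{theorem}

\subsubsection*{Outline of the proof of Theorem \ref{thm:rigid}}
Take two points with the same image in $S$. Their letters at level $k$ nearly determine long pieces of their common name. As $S$ is non-standard, few pairs of letters can produce nearly equal pieces. So the two letters form a pair in a set of small density. Transversality then forces $\theta_{k+1}\sim\theta_{k+1}'$ with probability tending to one, though with no rate. A second use of transversality, now with the relation $\sim$ itself, has summable errors and shows that the digits of the two points eventually agree. Thus a point of $S$ determines an orbit of $R$, which we use as a new clock.

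\subsection{Matching two orbits}
Say that $x,x'\in X$ are \emph{locked at level $k$} if $p_k(x)=p_k(x')$ and $\theta_{k+1}(x)\sim\theta_{k+1}(x')$. For $E\subset\Theta_k^2$ with $0<\beta(E)<1$, let
\[
D_k(E)=\big\{(x,x'):\ (\theta_k(x),\theta_k(x'))\in E,\ \ x,x'\text{ are not locked at level }k\big\}.
\]
We write $D_k$ when $E$ is the relation $\sim$.

\begin{lemma}\label{lem:count}
Let $n\ge h_{k+1}$, $0\le t_1<\dots<t_m<n$ and $0\le t_1'<\dots<t_m'<n$. For all $x,x'$ whose orbits are defined,
\[
\#\big\{i:\ (T^{t_i}x,T^{t_i'}x')\in D_k(E)\big\}\le\frac{108\,n}{\log(1/\beta(E))}.
\]
\end{lemma}
\begin{proof}
Each $i$ determines a pair of $(k+1)$-blocks, one in each orbit. An orbit segment of length $n$ meets at most $3n/h_{k+1}$ such blocks. By monotonicity, at most $6n/h_{k+1}$ different pairs occur.

Fix one of these pairs, with letters $\theta,\theta'$, and consider the counted indices $i$ which belong to it. Each gives a pair of digits $(p,p')$ with $(\varphi_{k,p}(\theta),\varphi_{k,p'}(\theta'))\in E$, and $p\neq p'$ if $\theta\sim\theta'$. Choose a maximal family of these pairs in which no first entry and no second entry is repeated. The family is strictly increasing in both entries, so by transversality it has at most $9N_k/\log(1/\beta(E))$ members.

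By maximality, every index under consideration shares one of its two $k$-blocks with a member of the family. A $k$-block carries at most $h_k$ indices. Hence the fixed pair of $(k+1)$-blocks contributes at most $18h_{k+1}/\log(1/\beta(E))$.
\end{proof}

\begin{corollary}\label{cor:join}
Every joining $\lambda$ of $T_A$ and $T_{A'}$ satisfies
\[
\lambda(D_k(E))\le\frac{108}{\min(\mu(A),\mu(A'))\,\log(1/\beta(E))}.
\]
In particular $\sum_k\lambda(D_k)<\infty$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{lem:count} to the first $m$ visits of $x$ to $A$ and of $x'$ to $A'$, with $n=\max(t_m,t_m')+1$. Almost surely $t_m/m\to1/\mu(A)$ and $t_m'/m\to1/\mu(A')$. Divide by $m$, use the ergodic theorem for $T_A\times T_{A'}$ and integrate.
\end{proof}

\begin{lemma}\label{lem:nonstd}
Let $k\ge9$ and let $P$ be a finite partition of $X$ such that $\theta_k(x)\sim\theta_k(x')$ whenever $x,x'$ lie in the same atom. Then $\kappa(P)\ge1$. Hence every factor containing $P$ is non-standard.
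\end{lemma}
\begin{proof}
Let $K\ge k$ and $n=h_{K+1}$, and suppose that $d(x[n],x'[n])<n$. A longest common subsequence gives more than $n/2$ pairs $(T^{t_i}x,T^{t_i'}x')$ whose letters at level $k$ are related. By Lemma \ref{lem:count}, at most $108n\sum_{l\ge k}2^{-l}<n/2$ of them lie in $D_k\cup\dots\cup D_K$. Any remaining pair is locked at the levels $k,\dots,K$ in turn, so its letters at level $K+1$ are related.

It follows that one of $\theta_{K+1}(x),\theta_{K+1}(T^nx)$ is related to one of $\theta_{K+1}(x'),\theta_{K+1}(T^nx')$. This event has $\mu\times\mu$-measure at most $4\cdot2^{-2^{K+1}}$. Now let $K\to\infty$ in \eqref{eq:kappa}.
\end{proof}

\subsection{Synchronization of the digits}
\begin{lemma}\label{lem:cluster}
Let $\pi$ be a factor map from $T_A$ onto $(Y,\nu,S)$, let $P$ be a finite partition of $Y$ and let $\varepsilon,\delta>0$. For every sufficiently small $\gamma>0$ there is $c>0$ with the following property. For all large $k$, with $m=\lfloor\gamma h_k\rfloor$, there is $A_k\subset A$ such that $\mu_A(A_k)\ge1-\delta$ and every $x\in A_k$ satisfies
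\[
\mu_A\big\{z:\ \theta_k(z)=\theta_k(x),\ d\big((\pi z)[m],(\pi x)[m]\big)\le\varepsilon m\big\}\ge\frac{c}{|\Theta_k|}.
\]
\end{lemma}
\begin{proof}
Put $a=\mu(A)$ and $\eta=\varepsilon/12$, and let $\gamma<\delta a^2/12$. Let $Q(x)$ be the atom of $P$ containing $\pi x$ if $x\in A$, and a blank symbol otherwise. Choose $l$ and a function $Q_0$ of $(s_l,\theta_l)$ with $\mu(Q\ne Q_0)<\eta a/4$. For $k\ge l$ put $n=\lceil2m/a\rceil$, and consider the points $x\in A$ such that
\begin{itemize}
\item $s_k(x)+n\le h_k$;
\item at least $m$ of the points $x,Tx,\dots,T^{n-1}x$ lie in $A$;
\item $Q\ne Q_0$ at no more than $\eta m$ of these $n$ points.
\end{itemize}
For large $k$, the first condition fails with $\mu_A$-probability at most $3\gamma/a^2<\delta/4$. By the ergodic theorem, the other two hold with probability tending to one. So these points have $\mu_A$-measure at least $1-\delta/2$ for large $k$.

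Divide $[0,h_k)$ into $L=\lceil2/(\eta\gamma)\rceil$ equal intervals. For large $k$ their length is at most $\eta m$. Sort the points above into at most $L|\Theta_k|$ cells, according to $\theta_k$ and the interval containing $s_k$.

Let $x,z$ lie in one cell. Their $Q_0$-names of length $n$ are subwords of a single word, determined by $\theta_k$, and start at most $\eta m$ places apart. These names are therefore at distance at most $2\eta m$. Changing a symbol costs at most $2$, so the $Q$-names are at distance at most $6\eta m$. Erasing the blanks does not increase the distance, and leaves words which begin with $(\pi x)[m]$ and $(\pi z)[m]$. By Lemma \ref{lem:prefix} these two prefixes are at distance at most $12\eta m=\varepsilon m$.

Finally put $c=\delta/(2L)$ and let $A_k$ be the union of the cells of $\mu_A$-measure at least $c/|\Theta_k|$. The other cells have total measure at most $\delta/2$.
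\end{proof}

\begin{proposition}\label{prop:sync}
Let $\pi,\pi'$ be factor maps from $T_A,T_{A'}$ onto the same non-standard transformation $(Y,\nu,S)$. Let $\lambda$ be a joining of $T_A$ and $T_{A'}$ under which $\pi x=\pi'x'$. Then $\lambda$-almost surely $p_k(x)=p_k(x')$ for all large $k$.
\end{proposition}
\begin{proof}
Choose $P$ with $\kappa(P)>0$, put $\varepsilon=\kappa(P)/3$ and fix $0<\delta<1/2$. Apply Lemma \ref{lem:cluster} to $\pi$ and $\pi'$ with common values of $\gamma$ and $c$, obtaining sets $A_k$ and $A_k'$. Define
\[
E_k=\big\{(\theta_k(x),\theta_k(x')):\ x\in A_k,\ x'\in A_k',\ (\pi x)[m]=(\pi'x')[m]\big\}.
\]
Then $(\theta_k(x),\theta_k(x'))\in E_k$ with $\lambda$-probability at least $1-2\delta$.

Fix an element of $E_k$. The pairs $(z,z')$ which have these two letters and satisfy $d((\pi z)[m],(\pi'z')[m])\le2\varepsilon m$ have $\mu_A\times\mu_{A'}$-measure at least $c^2/|\Theta_k|^2$. Summing over $E_k$ and using \eqref{eq:kappa}, we get
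\[
c^2\beta(E_k)\le(\nu\times\nu)\big\{d(y[m],y'[m])\le2\varepsilon m\big\}\xrightarrow[k\to\infty]{}0 .
\]
By Corollary \ref{cor:join}, $\lambda(D_k(E_k))\to0$. Therefore
\[
\liminf_{k\to\infty}\lambda\big(\theta_{k+1}(x)\sim\theta_{k+1}(x')\big)\ge1-2\delta .
\]
As $\delta$ is arbitrary, almost every pair has related letters at infinitely many levels.

By Corollary \ref{cor:join} and the Borel--Cantelli lemma, almost every pair lies in only finitely many $D_k$. Take a level beyond these at which its letters are related. The pair is locked at that level, so its letters at the next level are related. By induction it is locked at all higher levels.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
(i) Let $S$ act on $(Y,\nu)$ and write $\mu_A=\int\mu_y\,d\nu(y)$. Apply Proposition \ref{prop:sync} to $\int\mu_y\times\mu_y\,d\nu(y)$. It shows that for almost every $y$ the measure $o_*\mu_y$ is carried by a single $R$-orbit. Let $\omega(y)$ be the lexicographically first of its heaviest atoms, and define $u:A\to\mathbb{Z}$ by
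\[
\omega(\pi x)=R^{u(x)}o(x).
\]
If $r_n(x)\ge n$ is the $n$-th return time to $A$, then $\omega(S^ny)=R^{\tau(y,n)}\omega(y)$, where
\begin{equation}\label{eq:cocycle}
\tau(\pi x,n)=r_n(x)+u(T_A^nx)-u(x).
\end{equation}
The right hand side depends only on $\pi x$ and $n$, because $R$ has no periodic points.

Choose $U$ so that $B_0=\{y:\mu_y(|u|\le U)>1/2\}$ has positive measure. The map $T_A^n$ carries $\mu_y$ to $\mu_{S^ny}$. So if $y,S^ny\in B_0$, then $|u(x)|$ and $|u(T_A^nx)|$ are both at most $U$ on a set of positive $\mu_y$-measure, and \eqref{eq:cocycle} gives $\tau(y,n)\ge n-2U$. Since $S$ is aperiodic, there is $B\subset B_0$ of positive measure whose first return time $r_B$ always exceeds $2U$. Thus $\rho(y):=\tau(y,r_B(y))\ge1$ on $B$.

On $\pi^{-1}B$ define $\Psi(x)=T^{u(x)}x$. By \eqref{eq:cocycle},
\[
\Psi\big(T_{\pi^{-1}B}\,x\big)=T^{\rho(\pi x)}\Psi(x).
\]
Hence $\Psi$ is strictly increasing along each orbit. It is therefore injective and measure preserving, and the first return time of $\Psi(x)$ to the image of $\Psi$ is $\rho(\pi x)$. Consequently
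\[
T^j\Psi(x)\longmapsto(\pi x,j),\qquad x\in\pi^{-1}B,\quad 0\le j<\rho(\pi x),
\]
is a factor map from $T$ onto the tower over $S_B$ with height $\rho$. This tower is equivalent to $S$. The corresponding $\sigma$-algebra $\cA$ contains $\cO$, since $o(T^j\Psi x)=R^j\omega(\pi x)$. If $\cA=\cB$, then $\pi$ is one-to-one on $\pi^{-1}B$ modulo a null set, and so $\pi$ is an isomorphism.

(ii) There are $A\in\cA$, $A'\in\cA'$ and a factor map $\Phi_0$ from $(T|\cA)_A$ onto $S=(T|\cA')_{A'}$. So $S$ is a non-standard factor of both $T_A$ and $T_{A'}$. Apply Proposition \ref{prop:sync} to their relatively independent joining over $S$. It shows that $o(\Phi_0z)$ and $o(z)$ lie on one $R$-orbit for almost every $z$ in the domain of $\Phi_0$.

Now let $z$ be a typical point of $T|\cA$. The map $\Phi_0$ sends the visits of its orbit to $A$ into a single orbit of $T|\cA'$. That orbit contains exactly one point with digits $o(z)$, and we call this point $\Phi(z)$. The map $\Phi$ is equivariant and $o\circ\Phi=o$. Preimages of null sets under $\Phi$ are null, because the union of the orbits through a null set is null. The image measure is thus invariant and absolutely continuous, and by ergodicity $\Phi$ is measure preserving.
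\end{proof}

\section{Computation of the initial segments}\label{sec:ex}
By Theorem \ref{thm:rigid}, it remains to find the factors containing $\cO$ and the factor maps between them which preserve the digits. Both can be read from the \emph{self-joinings over the odometer}, meaning the self-joinings $\lambda$ of $T$ under which $o(x)=o(x')$.

For such a $\lambda$ write $\theta_k=\theta_k(x)$ and $\theta_k'=\theta_k(x')$. Invariance under $T\times T$ shows that $s_{k+1}$ is uniform and independent of $(\theta_{k+1},\theta_{k+1}')$. Since the lists are balanced, this has the following consequence.
\begin{itemize}
\item[$(*)$] Given $(\theta_{k+1},\theta_{k+1}')$, the pair $(\theta_k,\theta_k')$ is its image under a uniformly chosen member of $\cH_k$, and $s_k$ is uniform and independent of this choice.
\end{itemize}

\subsection{Partially ordered sets}
Let $J$ be a nonempty, finite or countable, partially ordered set, and put $\dn j=\{i:i\le j\}$. A set $I\subset J$ is a \emph{down-set} if $\dn j\subset I$ for all $j\in I$. Choose nonempty finite sets $J_k$ increasing to $J$ and integers $M_k\ge|J_k|\,2^{2^k}$. Let $\Theta_k=[M_k]^{J_k}$, two letters being related if they agree in at least one coordinate. Let $\cH_k$ consist of all maps $\varphi:\Theta_{k+1}\to\Theta_k$ such that, for each $j\in J_k$, the coordinate $\varphi(\theta)(j)$ depends only on the restriction of $\theta$ to $\dn j\cap J_{k+1}$.

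Suppose that $\theta,\theta'\in\Theta_{k+1}$ agree exactly on $Z\subset J_{k+1}$. For a uniform $\varphi\in\cH_k$, the pair $(\varphi(\theta),\varphi(\theta'))$ is then uniform among the pairs which agree on
\[
Z^-=\{j\in J_k:\ \dn j\cap J_{k+1}\subset Z\}\subset Z.
\]
In particular $\cH_k$ is admissible. Let $T$ be any transformation built from these data as in Section \ref{sec:def}.

For $I\subset J$ let $\cF_{I,k}$ be generated by $s_k$ and the restriction of $\theta_k$ to $I\cap J_k$. If $I$ is a down-set, the $\cF_{I,k}$ increase to an invariant $\sigma$-algebra $\cF_I$. We have $\cF_\emptyset=\cO$ and $\cF_J=\cB$.

\begin{lemma}\label{lem:joinposet}
For every self-joining $\lambda$ over the odometer there is a random down-set $W=W(x,x')$ such that, for all $f,f'\in L^2(\mu)$,
\begin{equation}\label{eq:joinposet}
\int f(x)f'(x')\,d\lambda=\int\big\langle\EE(f\mid\cF_W),f'\big\rangle\,d\lambda .
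\end{equation}
\end{lemma}
\begin{proof}
Let $Z_k\subset J_k$ be the set on which $\theta_k$ and $\theta_k'$ agree. Always $Z_k\supset Z_{k+1}^-$, and by $(*)$ the inclusion is strict with probability at most $|J_k|/M_k$. So almost surely there is $k_1$ such that $Z_k=Z_{k+1}^-$ for $k\ge k_1$. From $k_1$ on the sets $Z_k$ increase. Let $W$ be their limit.

Let $j\in W$. For all large $k$ we have $j\in Z_k=Z_{k+1}^-$, that is, $\dn j\cap J_{k+1}\subset Z_{k+1}$. At any level this inclusion implies $\dn j\cap J_k\subset Z_{k+1}^-\subset Z_k$, so it holds at all levels. Hence $W$ is a down-set and $Z_{k+1}^-=Z_k=W\cap J_k$ for $k\ge k_1$.

If $f,f'$ are functions of $(s_l,\theta_l)$ and $k\ge l$, then $(*)$ gives
\[
\int f(x)f'(x')\,d\lambda=\int\big\langle\EE(f\mid\cF_{Z_{k+1}^-,\,k}),f'\big\rangle\,d\lambda .
\]
Let $k\to\infty$ and use martingale and bounded convergence. This proves \eqref{eq:joinposet} for a dense set of functions, and both sides are continuous in $f,f'\in L^2(\mu)$.
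\end{proof}

\begin{lemma}\label{lem:factors}
The invariant $\sigma$-algebras containing $\cO$ are exactly the $\cF_I$, where $I$ is a down-set. Moreover, $\cF_{I'}\subset\cF_I$ if and only if $I'\subset I$.
\end{lemma}
\begin{proof}
Let $\cA\supset\cO$ be invariant. For the relatively independent self-joining over $\cA$, formula \eqref{eq:joinposet} gives
\[
\|\EE(f\mid\cA)\|_2^2=\int\|\EE(f\mid\cF_W)\|_2^2\,d\lambda .
\]
If $f\in L^2(\cA)$, this forces $f\in L^2(\cF_W)$ almost surely. If $f\perp L^2(\cA)$, it forces $f\perp L^2(\cF_W)$ almost surely. Using countable dense subsets of these two spaces, we get $\cA=\cF_W$ for almost every $W$.

Clearly $I'\subset I$ implies $\cF_{I'}\subset\cF_I$. For the converse, let $j\in J_k\setminus I$. We show that $\theta_k(j)$ is not $\cF_I$-measurable. For $K>k$, take two points which are conditionally independent over $\cF_{I,K}$. They share the digits below level $K$, which are uniform and independent of their letters at level $K$. Their $j$-th coordinates agree at level $K$ with probability $1/M_K$. If these coordinates differ at level $l+1$, where $k\le l<K$, then they agree at level $l$ with conditional probability $1/M_l$. The probability that they agree at level $k$ therefore satisfies
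\[
\sum_{v\in[M_k]}\big\|\EE\big(\mathbf{1}_{\{\theta_k(j)=v\}}\mid\cF_{I,K}\big)\big\|_2^2\le\sum_{l\ge0}2^{-2^l}<1 .
\]
If $\theta_k(j)$ were $\cF_I$-measurable, the left hand side would tend to $1$ as $K\to\infty$.
\end{proof}

\begin{theorem}\label{thm:poset}
The map sending a down-set $I$ to the class of $T|\cF_I$ is an order isomorphism onto the initial segment of $T$.
\end{theorem}
\begin{proof}
The factor $T|\cF_\emptyset$ is standard. By Theorem \ref{thm:rigid}(i) and Lemma \ref{lem:factors}, every non-standard class below $T$ contains some $T|\cF_I$. So the map is onto, and it is clearly monotone. It remains to show that $T|\cF_{I'}\preceq T|\cF_I$ implies $I'\subset I$.

We may assume that $I'$ contains some $j$. Lemma \ref{lem:nonstd}, applied to the partition by $\theta_k(j)$ for a large $k$, shows that $T|\cF_{I'}$ is non-standard. Let $\Phi$ be given by Theorem \ref{thm:rigid}(ii), and extend its graph to a self-joining $\lambda$ of $T$. This is a self-joining over the odometer. For $f'\in L^2(\cF_{I'})$ and $f=f'\circ\Phi\in L^2(\cF_I)$ we have $f(x)=f'(x')$ almost surely. By \eqref{eq:joinposet},
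\[
\|f\|_2^2=\|f'\|_2^2=\int\big\langle\EE(f\mid\cF_W),f'\big\rangle\,d\lambda .
\]
Equality in the Cauchy--Schwarz inequality gives $f'=\EE(f\mid\cF_W)=f$ for almost every $W$. Thus $\cF_{I'}\subset\cF_I$, and $I'\subset I$ by Lemma \ref{lem:factors}.
\end{proof}

\begin{theorem}\label{thm:atoms}
There are pairwise inequivalent non-standard transformations $T^{(b)}$, $b\in\{0,1\}^{\mathbb{N}}$, of zero entropy such that every proper factor of every transformation equivalent to some $T^{(b)}$ is standard.
\end{theorem}
\begin{proof}
First let $T$ be built from a one-point set $J$. It is non-standard, and its only factors containing $\cO$ are $\cO$ and $\cB$. Since $T|\cO$ is standard, Theorem \ref{thm:rigid}(i) shows that every factor map from an induced map of $T$ onto a non-standard transformation is an isomorphism.

Let $T'$ be equivalent to $T$ and let $\pi$ be a factor map from $T'$ onto a non-standard $S$. By Lemma \ref{lem:small}, if $B$ has small enough positive measure, then $T'_{\pi^{-1}B}$ is isomorphic to an induced map of $T$. Its factor $S_B$ is non-standard. So $\pi$ is one-to-one on $\pi^{-1}B$, and hence it is an isomorphism.

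To obtain a continuum, let $M_k=2^{2^k+1}$ and $\Sigma_k=\{0,1\}^k$. Apply Proposition \ref{prop:list} to the family of all maps $[M_{k+1}]^{\Sigma_k}\to[M_k]^{\Sigma_k}$ which act on each coordinate separately, with $N_k\ge M_{k+1}^2$. As before, letters are related if they agree in some coordinate. The list stays balanced and transversal if we keep only one or two coordinates. Indeed, two shorter letters can be extended so that they differ in all other coordinates, and pulling back a set $E$ preserves its density.

Let $T^{(b)}$ be built by keeping the coordinate $(b_1,\dots,b_k)$ at level $k$. It is of the one-point type just treated. If $b\ne b'$, the two chosen coordinates are different from some level $l$ on. Keep both at the levels $k\ge l$ and renumber these levels from zero. This gives a transformation of the type in Theorem \ref{thm:poset}, where $J=\{1,2\}$ consists of two incomparable points. Its factors $\cF_{\{1\}}$ and $\cF_{\{2\}}$ are the maps induced by $T^{(b)}$ and $T^{(b')}$ on $\{s_l=0\}$. By Theorem \ref{thm:poset} they are inequivalent.
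\end{proof}

\subsection{Finite groups}
Let $G$ be a finite group, acting on $\Theta_k=G\times[2^{2^k}]$ by left multiplication in the first coordinate. Two letters are related if they lie in the same $G$-orbit. Let $\cH_k$ consist of all $G$-equivariant maps $\Theta_{k+1}\to\Theta_k$. Such a map is specified by arbitrary images of one point from each orbit, so $\cH_k$ is admissible. Let $T$ be built from these data. By acting on all the letters, $G$ acts freely on $X$, preserves $\mu$ and commutes with $T$. For a subgroup $H$, let $\cB^H\supset\cO$ be the $\sigma$-algebra of $H$-invariant sets.

\begin{theorem}\label{thm:group}
The non-standard classes majorized by $T$ are exactly those of the factors $T|\cB^H$. Moreover, $T|\cB^{H'}\preceq T|\cB^H$ if and only if $gHg^{-1}\subset H'$ for some $g\in G$. The two factors are equivalent if and only if $H$ and $H'$ are conjugate.
\end{theorem}
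\begin{proof}
Each $T|\cB^H$ is non-standard, by Lemma \ref{lem:nonstd} for the partition by the $G$-orbit of $\theta_9$.

Let $\lambda$ be a self-joining over the odometer. For $g\in G$, the events $\{\theta_k'=g\theta_k\}$ decrease to $\{x'=gx\}$. Let $c_g$ be the measure of the last event and put $c_*=1-\sum_gc_g$. If $\theta_{k+1}\not\sim\theta'_{k+1}$, then $\theta_k,\theta_k'$ are conditionally independent and uniform, by $(*)$. Conditioning on the letters at level $k+1$ and letting $k\to\infty$, as in Lemma \ref{lem:joinposet}, we obtain
\begin{equation}\label{eq:joingroup}
\int f(x)f'(x')\,d\lambda=c_*\big\langle\EE(f\mid\cO),f'\big\rangle+\sum_{g\in G}c_g\langle f,f'\circ g\rangle .
\end{equation}

Let $\cA\supsetneq\cO$ be invariant and let $\lambda$ be relatively independent over $\cA$. Taking $f=f'\in L^2(\cA)$ in \eqref{eq:joingroup} shows that $c_*=0$ and that $f\circ g=f$ whenever $c_g>0$. So $\cA\subset\cB^H$, where $H$ is generated by these $g$. Conversely, for $f\in L^2(\cB^H)$ the formula gives $\|\EE(f\mid\cA)\|_2=\|f\|_2$. Thus $\cA=\cB^H$, and the first assertion follows from Theorem \ref{thm:rigid}(i).

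Suppose that $T|\cB^{H'}\preceq T|\cB^H$. Take $\Phi$ from Theorem \ref{thm:rigid}(ii) and extend its graph to a self-joining $\lambda$. For $f'\in L^2(\cB^{H'})$ and $f=f'\circ\Phi$, the left hand side of \eqref{eq:joingroup} equals $\|f\|_2^2=\|f'\|_2^2$. A nonzero $f'\perp L^2(\cO)$ shows that $c_*=0$. Fix $g$ with $c_g>0$. Then $f'\circ g=f$ is $H$-invariant for every $H'$-invariant $f'$. Since the action is free, $gHg^{-1}\subset H'$.

Conversely, if $gHg^{-1}\subset H'$, then $x\mapsto gx$ induces a factor map from $T|\cB^H$ onto $T|\cB^{H'}$, which is an isomorphism when $gHg^{-1}=H'$. The last assertion follows.
\end{proof}

\begin{corollary}
There are two classes of zero entropy with no greatest lower bound, and two with no least upper bound.
\end{corollary}
\begin{proof}
Take $G=A_5$ and write $K(H)$ for the class of $T|\cB^H$. Up to conjugacy, the subgroups containing elements of orders $2$ and $3$ are $S_3$, $A_4$ and $A_5$, and the first two are incomparable. All lower bounds of $K(C_2)$ and $K(C_3)$ lie below $T$, so $K(S_3)$ and $K(A_4)$ are two distinct maximal ones.

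A least upper bound of $K(S_3)$ and $K(A_4)$ would be a lower bound of $K(C_2)$ and $K(C_3)$ lying above both of these maximal ones, which is impossible.
\end{proof}

\section{Appendix}
We collect three elementary facts, none of which is new. The first is closely related to the standardness criterion of Katok and Sataev \cite{KS}.

\begin{lemma}\label{lem:kingman}
The limit in \eqref{eq:kappa} exists and is constant almost everywhere.
\end{lemma}
\begin{proof}
The functions $d(y[m],y'[m])$ are subadditive over $S\times S$, so the limit exists by Kingman's theorem. Replacing $y$ by $Sy$, or $y'$ by $Sy'$, changes them by at most $2$. The limit is therefore invariant in each variable separately, and it is constant because $S$ is ergodic.
\end{proof}

\begin{lemma}\label{lem:prefix}
If the words $u,v$ have length at least $m$, then their prefixes of length $m$ are at distance at most $2d(u,v)$.
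\end{lemma}
\begin{proof}
Match $u$ and $v$ along a longest common subsequence. The matching is monotone, so one of the two prefixes has all its matched symbols matched into the other prefix. It has at most $d(u,v)$ unmatched symbols. Hence the prefixes have a common subsequence of length at least $m-d(u,v)$.
\end{proof}

The last lemma is a basic tool of the theory, see \cite{ORW}. It is also the reason why majorization is transitive and depends only on the classes.

\begin{lemma}\label{lem:small}
Let $(Y,\nu,S)$ be an aperiodic transformation and let $0<\nu(C)<\nu(A)$. Then $S_C$ is isomorphic to $S_{C'}$ for some $C'\subset A$.
\end{lemma}
\begin{proof}
Along a typical orbit, list in order the visits $(c_i)_{i\in\mathbb{Z}}$ to $C$ and $(a_j)_{j\in\mathbb{Z}}$ to $A$. Let $a_{j(i)}$ be the first visit to $A$ which is not earlier than $c_i$. By the ergodic theorem, $j(l)-l\to-\infty$ as $l\to-\infty$. So
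\[
\sigma(i)=i+\max_{l\le i}\big(j(l)-l\big)
\]
is finite and strictly increasing. The map $c_i\mapsto a_{\sigma(i)}$ does not depend on where the two enumerations start. It is measurable and preserves the order on each orbit, so it conjugates $S_C$ to the map induced on its image.
\end{proof}

\end{document}
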